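\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\title[Subdiffusive relaxation and the Ising model]{A criterion for subdiffusive relaxation, with application to the critical Ising model}
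\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dynamical critical exponent of the two-dimensional Ising model is strictly larger than $2$. More precisely, there exists $\delta>0$ such that the critical Glauber dynamics in a box of side $L$ has spectral gap at most $CL^{-2-\delta}$, for every boundary condition. We also show that the magnetization field does not move on the diffusive time scale. These results come from a general criterion for monotone planar spin systems.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to show that the critical planar Ising model relaxes more slowly than a diffusion, by a power of the length scale. In the heat-bath Glauber dynamics, each spin is resampled at rate one from its conditional law given the others. At the critical inverse temperature $\beta_c$, fluctuations on scale $L$ are expected to relax in a time of order $L^z$, where $z$ is called the dynamical critical exponent.

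The equilibrium picture is well understood. Let $S_a(y)$ be the square of side $a$ centered at $y$. The magnetization field
\begin{equation}\label{e:field}
\Phi_a := a^{-\frac18}\sum_{y\in\Z^2}\sigma_y\,\mathbf 1_{S_a(ay)}
\end{equation}
has a conformally covariant limit as $a\to0$ \cite{CGN,CHI}. Furlan and Mourrat \cite{FM} showed that its regularity exponent is $-\frac18$, so that it is singular with respect to the $P(\varphi)$ fields. Those fields are invariant measures of parabolic stochastic PDEs, and the $\Phi^4_2$ equation does arise from Glauber dynamics when the interaction is of Kac type \cite{MW}. One would like to know whether the nearest-neighbor dynamics is also parabolic, in the sense that $z=2$, or whether time scales anomalously as well.

The second alternative has long been predicted. The expansion of Halperin, Hohenberg and Ma \cite{HHM} gives $z>2$ just below four dimensions, and numerical work gives $z\approx2.167$ in the plane \cite{NB}. On the rigorous side, using the magnetization as a test function gives $z\ge\frac74$, see \cite{Hal,LS}. Lubetzky and Sly \cite{LS} proved that the relaxation time is at most polynomial in $L$. More recently, Masaoka, Soejima and Watanabe \cite{MSW} obtained $z\ge2$ in every dimension, using an inequality of Gosset and Huang \cite{GH}; closely related gap bounds appear in \cite{Kn,GM}. To our knowledge, this is the best lower bound available. The arguments behind it apply to general local reversible dynamics, a class in which the value $2$ is attained.

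We go beyond this value by comparing the Glauber dynamics with the resampling of large blocks. For an integer $r\ge1$ and $x\in\Z^2$, let $b_{r,x}:=rx+[-r,2r)^2$, and set
\begin{equation}\label{e:Er}
\cE_r(F):=\sum_{x\in\Z^2}\E\big[\Var\big(F\mid\text{spins outside }b_{r,x}\big)\big].
\end{equation}
Here is the special case of our criterion, Theorem~\ref{t:crit}, that concerns the Ising model. We write $(\sigma(t))_{t\ge0}$ for the stationary heat-bath dynamics.

\begin{thm}\label{t:main}
There exist $\delta>0$ and $C<\infty$ such that the following holds for the Ising model on any finite subset of $\Z^2$, at any inverse temperature $\beta\in[0,\beta_c]$, with any site-dependent external field. For every increasing function $F$, every integer $R\ge1$ and every $t\ge0$,
\begin{equation}\label{e:main}
\E\Big[\big(F(\sigma(t))-F(\sigma(0))\big)^2\Big]\le C\Big(1+\frac{t}{R^{2+\delta}}\Big)\cE_R(F).
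\end{equation}
\end{thm}

In words, a time $R^{2+\delta}$ of Glauber dynamics achieves no more than a bounded number of sweeps with blocks of size $R$. Boundary conditions are included, since they act as fields on the boundary sites.

The proof gains a constant factor over diffusive scaling between two scales $r$ and $Kr$, with $K$ large and fixed, and then iterates. Any function can be smoothed by conditioning on parallel lines and averaging over their position. This yields the diffusive factor $K^{-2}$, and the gradient of the smoothed function at a given point sees only the nearby spins that lie along one line. We then average over many directions. What survives this averaging can depend on only a few of the scales between $r$ and $Kr$. On the other hand, we show that the gradient of a slowly relaxing \emph{increasing} function depends on every sufficiently long range of scales. The two gradients are therefore almost orthogonal, and this is the source of the gain.

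Several tools are borrowed. Averaging over the position of a boundary is familiar from Varadhan's non-gradient method \cite{Var}. We use the detectability lemma \cite{AALV,AAV}, and a weighted version of Knabe's argument \cite{Kn} in the manner of \cite{GM}. The passage from a gain at one scale to an exponent is analogous to resistance estimates on the Sierpi\'nski carpet \cite{BB}. The only inputs specific to the Ising model are the crossing estimates of \cite{DHN}, an inequality of Ding, Song and Sun \cite{DSS}, and the size of the two-point function.

\smallskip

We now turn to the consequences. Let $\Lambda_L:=[-\frac L2,\frac L2)^2\cap\Z^2$, and let $\delta$ be as above, reduced if necessary.

\begin{thm}\label{t:gap}
There exists $C<\infty$ such that for every $L\ge1$, the Glauber dynamics on $\Lambda_L$ at $\beta_c$, with free, periodic or arbitrary fixed boundary condition, satisfies
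\[
\gap\le C L^{-2-\delta}.
\]
In particular, its mixing time is at least a constant times $L^{2+\delta}$.
\end{thm}

In the next statement, $\Phi_a(t)$ is the field \eqref{e:field} built from $\sigma(t)$, and $\mathcal C^\gamma_{\mathrm{loc}}$ is the local H\"older space of \cite{FM}.

\begin{thm}\label{t:plane}
Consider the stationary Glauber dynamics on $\Z^2$.
\begin{enumerate}
\item Let $\beta=\beta_c$ and $t_a=o(a^{-2-\delta})$. For every $\gamma<-\frac18$, the difference $\Phi_a(t_a)-\Phi_a(0)$ tends to $0$ in probability in $\mathcal C^\gamma_{\mathrm{loc}}(\R^2)$ as $a\to0$.
\item Let $\beta=\beta_c$. There exists $c>0$ such that for every $t\ge1$,
\[
\E[\sigma_0(0)\sigma_0(t)]\ge c\,t^{-\frac1{8+4\delta}}.
\]
\item There exists $C<\infty$ such that for every $\beta<\beta_c$, the spectral gap is at most $C\chi(\beta)^{-\frac47(2+\delta)}$, where $\chi$ is the susceptibility.
\end{enumerate}
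\end{thm}

By (1), the parabolic rescaling of the dynamic magnetization field converges, in the sense of finite-dimensional marginals, to a process that is constant in time. Since $\chi(\beta)$ is of order $(\beta_c-\beta)^{-7/4}$ \cite{WMTB}, the bound in (3) is of order $(\beta_c-\beta)^{2+\delta}$. The value of $\delta$ given by the proof is tiny. We do not prove that the exponent $z$ exists, nor do we construct a limit on the correct time scale.

\smallskip

Section~\ref{s:crit} introduces monotone planar systems and proves the general criterion. Section~\ref{s:ising} checks its hypothesis for the Ising model and derives the three theorems above. Three lemmas of a standard nature are proved in Appendix~\ref{s:app}.

\section{Criterion for subdiffusive relaxation}\label{s:crit}

We first fix the setting. The open Euclidean ball of center $p$ and radius $r$ is denoted by $B(p,r)$.

\begin{defi}
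A \emph{monotone planar system} consists of a finite graph $V$, a map $\pi:V\to\Z^2$ and a probability measure $\mu$ with full support on $\{-1,1\}^V$, such that:
\begin{itemize}
\item $\pi$ is at most four-to-one, and $|\pi(v)-\pi(v')|\le1$ when $v,v'$ are neighbors;
\item for every $A\subset V$, the conditional law of $\sigma_A$ given $\sigma_{A^c}$ depends only on the spins adjacent to $A$;
\item $\mu(\sigma\vee\sigma')\mu(\sigma\wedge\sigma')\ge\mu(\sigma)\mu(\sigma')$ for all $\sigma,\sigma'$.
\end{itemize}
\end{defi}

The map $\pi$ is there to accommodate the torus, and the reader may think of $V\subset\Z^2$. A subset of $\R^2$ is identified with its preimage under $\pi$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$, and introduce the orthogonal projections
\[
E_AF:=\mu(F\mid\sigma_{A^c}),\qquad P_A:=1-E_A.
\]
Two sets are \emph{separated} if they are disjoint and no edge joins them. The following facts are used throughout.
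\begin{itemize}
\item If $A\subset B$, then $E_AE_B=E_BE_A=E_B$ and $P_A\le P_B$.
\item If $A$ and $B$ are separated, then $E_AE_B=E_BE_A=E_{A\cup B}$, and therefore $P_{A\cup B}\le P_A+P_B$.
\item Every spin on which $E_AF$ depends is either adjacent to $A$ or a spin on which $F$ depends.
\item (FKG) The operator $E_A$ preserves increasing functions. If $F$ and $G$ are increasing in $\sigma_A$, then $\la P_AF,G\ra\ge0$.
\end{itemize}
The Glauber dynamics has generator $-H$, where $H:=\sum_{v\in V}P_{\{v\}}$. We also set $H_r:=\sum_{x\in\Z^2}P_{b_{r,x}}$, so that $\cE_r(F)=\la F,H_rF\ra$ and $H\le4H_1$. When $r$ is clear, we write $b_x$ for $b_{r,x}$. Note that $b_x$ and $b_{x'}$ are separated as soon as $|x-x'|_\infty\ge4$.

A \emph{pinned measure} is a measure obtained by conditioning $\mu$ on the values of any set of spins. For disjoint $A,B\subset V$, let $\kappa(A,B)$ be the least $\kappa\ge0$ such that, for every pinned measure $\nu$, the joint law of $(\sigma_A,\sigma_B)$ under $\nu$ lies between $e^{-\kappa}$ and $e^{\kappa}$ times the product of its marginals. This quantity is symmetric and monotone in $A$ and $B$. By the chain rule for conditional probabilities,
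\begin{equation}\label{e:subadd}
\kappa(A\cup A',B)\le\kappa(A,B)+\kappa(A',B).
\end{equation}

\begin{defi}
Let $C_0<\infty$ and $\alpha\in(0,1]$. A monotone planar system is \emph{$(C_0,\alpha)$-mixing} if for every $p\in\R^2$, $r\ge\frac12$ and $R\ge2r$,
\begin{equation}\label{e:mix}
\kappa\big(B(p,r),B(p,R)^c\big)\le C_0\,(r/R)^\alpha.
\end{equation}
\end{defi}

For the rest of the section we fix such a system. Constants depend only on $C_0$, $\alpha$ and the parameters indicated. Covering $A$ with balls of radius $\rho/2$ and using \eqref{e:subadd}, we get
\begin{equation}\label{e:mix2}
\rho\ge1,\quad \diam A\le n\rho,\quad \dist(A,B)\ge\rho\quad\Longrightarrow\quad\kappa(A,B)\le C(n).
\end{equation}
A joint law that dominates $e^{-\kappa}$ times the product of its marginals is a mixture of that product and of another coupling. Hence, under any pinned measure,
\begin{equation}\label{e:corr}
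\big|\mathrm{Cov}\big(f(\sigma_A),g(\sigma_B)\big)\big|\le\big(1-e^{-\kappa(A,B)}\big)\sqrt{\Var f\,\Var g}.
\end{equation}

The next three lemmas are proved in the appendix.

\begin{lem}[Bounded sets]\label{l:bounded}
If $r\ge1$ is an integer and $\diam U\le nr$, then $P_U\le C(n)\sum_{x:\,b_{r,x}\cap U\neq\emptyset}P_{b_{r,x}}$.
\end{lem}

\begin{lem}[Chains]\label{l:chain}
There exists an integer $\ell$ with the following property. Let $U\subset\R^2$ be cut into pieces $(U_i)_{i\in\Z}$ in one of two ways:
\begin{enumerate}
\item[(a)] $U$ lies in a strip of width $R\ge1$ parallel to a unit vector $e$, and $U_i=\{p\in U: iR\le p\cdot e<(i+1)R\}$;
\item[(b)] $U$ is disjoint from $B(p_0,1)$, and $U_i=\{p\in U:2^i\le|p-p_0|<2^{i+1}\}$.
\end{enumerate}
Let $U^s$ be the union of the $U_i$ with $i\not\equiv s \pmod\ell$. Then
\[
P_U\le\frac2\ell\sum_{s=1}^\ell P_{U^s}.
\]
\end{lem}

The runs of $\ell-1$ consecutive pieces that make up $U^s$ will be called its \emph{segments}. They are pairwise separated.

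\begin{lem}[Detectability lemma \cite{AAV}]\label{l:dl}
Let $E_1,\dots,E_n$ be orthogonal projections, each commuting with all but at most $D$ of the others. If $\phi=E_n\cdots E_1\psi$, then
\[
\sum_{i=1}^n\|(1-E_i)\phi\|^2\le D^2\big(\|\psi\|^2-\|\phi\|^2\big).
\]
\end{lem}

Our first proposition is the diffusive estimate, in a form that records where the gradient of the test function is measurable.

\begin{prop}[Smoothing in one direction]\label{p:smooth}
There exists $C_1<\infty$ such that the following holds. Let $r\ge1$ be an integer, $K\ge1000$ an even integer, $R=Kr$, and $e$ a unit vector. For every function $F$, there exists a function $F_e$ such that
\begin{equation}\label{e:smooth}
\|F_e-F\|\le C_1\,\cE_R(F)^{\frac12},\qquad \cE_r(F_e)^{\frac12}\le\frac{C_1}K\,\cE_R(F)^{\frac12}.
\end{equation}
Moreover, for every $x\in\Z^2$, the function $P_{b_{r,x}}F_e$ does not depend on the spins in
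\begin{equation}\label{e:support}
\{p\in B(rx,R/5):|(p-rx)\cdot e|>25r\}.
\end{equation}
\end{prop}

\begin{proof}
For $j\in\Z/K\Z$, define the layer
\[
L_j:=\{p\in\R^2:p\cdot e\in[jr,(j+1)r)+R\Z\}.
\]
An edge can only join equal or consecutive layers. The complement of $L_j$ is thus a union of pairwise separated strips of width less than $R$. Apply Lemma~\ref{l:chain}(a) to each strip, and Lemma~\ref{l:bounded} at scale $R$ to each segment. A block $b_{R,x}$ meets a bounded number of segments, so
\begin{equation}\label{e:strips}
P_{L_j^c}\le CH_R.
\end{equation}

Let $G:=\mu(F\mid\sigma_{L_{K/2}})$. For $0\le j<K/2$, let $\Sigma_j:=L_{-j}\cup\dots\cup L_j$ and $G_j:=\mu(G\mid\sigma_{\Sigma_j})$. The sequence $(G_j)$ is a martingale, and $G_j$ depends only on the spins in $L_j\cup L_{-j}$. By \eqref{e:strips},
\begin{equation}\label{e:G0}
\|F-G\|+\|F-G_0\|\le C\,\cE_R(F)^{\frac12}.
\end{equation}

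Let $J$ be the set of multiples of $30$ in $[K/8,3K/8]$, so that $|J|\ge K/200$. For $j\in J$, let $\tilde G_j$ be obtained from $G_j$ by applying once, in any order, each operator $E_{b_{r,x}}$ such that $b_{r,x}$ meets $L_j\cup L_{-j}$. These blocks have diameter less than $5r$, so they avoid $\Sigma_{j-30}$. It follows that
\[
\mu(\tilde G_j\mid\sigma_{\Sigma_{j-30}})=G_{j-30}.
\]
In particular, $\|G_{j-30}\|\le\|\tilde G_j\|\le\|G\|$, and
\begin{equation}\label{e:Gt}
\|\tilde G_j-G_0\|^2=\|\tilde G_j\|^2-\|G_0\|^2\le\|G-G_0\|^2.
\end{equation}
The remaining block operators leave $G_j$ unchanged. We may therefore use Lemma~\ref{l:dl} with all the blocks, putting the remaining ones first. This gives $\cE_r(\tilde G_j)\le C(\|G_j\|^2-\|G_{j-30}\|^2)$, and the sum telescopes:
\begin{equation}\label{e:tele}
\sum_{j\in J}\cE_r(\tilde G_j)\le C\|G-G_0\|^2\le C\,\cE_R(F).
\end{equation}

We set $F_e:=|J|^{-1}\sum_{j\in J}\tilde G_j$. The first bound in \eqref{e:smooth} follows from \eqref{e:G0} and \eqref{e:Gt}. The function $\tilde G_j$ depends only on the layers whose index is within $6$ of $\pm j$. If $P_{b_{r,x}}\tilde G_j\ne0$, then $b_{r,x}$ lies in the layers with index within $11$ of $\pm j$. For a given $x$, this happens for at most one $j\in J$. Hence $\cE_r(F_e)=|J|^{-2}\sum_j\cE_r(\tilde G_j)$, and \eqref{e:tele} gives the second bound.

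Finally, for this value of $j$, the function $P_{b_{r,x}}\tilde G_j$ depends only on the layers with index within $12$ of $\pm j$. These form strips of width $25r$, at mutual distance at least $(K/4-25)r\ge R/5$, and one of them contains $rx$. This proves the last assertion.
\end{proof}

We now show that an average over many directions is insensitive to most scales. For $N\ge2$ and $1\le i\le N$, let $e_i:=(\cos\frac{i\pi}N,\sin\frac{i\pi}N)$.

\begin{prop}[Averaging over directions]\label{p:dir}
Let $p_0\in\R^2$, $r\ge1$, and
\[
S_i:=\{p:|(p-p_0)\cdot e_i|\le25r\}.
\]
Let $A_1,\dots,A_m$ be pairwise separated subsets of $B(p_0,100Nr)^c$. For each $i\le N$, let $g_i$ be a function that does not depend on the spins in $(\bigcup_jA_j)\setminus S_i$. Then $\bar g:=N^{-1}\sum_ig_i$ satisfies
\begin{equation}\label{e:dir}
\frac1m\sum_{j=1}^m\|P_{A_j}\bar g\|^2\le\Big(\frac1N+\frac{C(N)}m\Big)\frac1N\sum_{i=1}^N\|g_i\|^2.
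\end{equation}
\end{prop}

\begin{proof}
Fix $i\ne i'$. For a set $U$, write $X_U:=E_{U\setminus S_i}$, $Y_U:=E_{U\setminus S_{i'}}$ and $q(U):=\|X_UY_U-E_U\|$. The proof has three steps.

\smallskip

\emph{Step 1.} We record two algebraic facts. Two orthogonal projections $X,Y$ satisfy $\|XY\|\le q$ if and only if $X+Y\le1+q$. Applied to $X_U-E_U$ and $Y_U-E_U$, this shows that for $q\in[0,1]$,
\begin{equation}\label{e:two}
q(U)\le q\quad\Longleftrightarrow\quad(1-q)P_U\le P_{U\setminus S_i}+P_{U\setminus S_{i'}}.
\end{equation}
The second fact is the tensorization of maximal correlation \cite{Wit}. Let $W$ be the union of pairwise separated sets $W_1,\dots,W_n$, with $q(W_j)\le q$ for each $j$. The projections
\[
\Pi_I:=\prod_{j\in I}P_{W_j}\prod_{j\notin I}E_{W_j}\qquad(I\subset\{1,\dots,n\})
\]
are mutually orthogonal, sum to $1$, and commute with $X_W$ and $Y_W$. Moreover, $X_WY_W=\prod_jX_{W_j}Y_{W_j}$, where the $j$-th factor is the identity on the range of $E_{W_j}$ and has norm at most $q$ on the range of $P_{W_j}$. Thus $\|X_WY_W\Pi_I\|\le q^{|I|}$. Since $\sum_jP_{W_j}=\sum_I|I|\,\Pi_I$, we obtain
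\begin{equation}\label{e:tensor}
q(W)\le q\qquad\text{and}\qquad\Big\|X_WY_W\sum_jP_{W_j}\Big\|\le\sup_{k\ge0}kq^k.
\end{equation}

\smallskip

\emph{Step 2.} We show that there exists $q=q(N)<1$ such that $q(U)\le q$ for every $U\subset B(p_0,100Nr)^c$. Cut $U$ as in Lemma~\ref{l:chain}(b), and let $W$ be a nonempty segment of $U^s$. On $W$, the distance to $p_0$ lies in $[\rho,2^\ell\rho]$ for some $\rho\ge100Nr$. Every vector $w$ satisfies $|w|\le N(|w\cdot e_i|+|w\cdot e_{i'}|)$. Therefore
\[
\dist(W\cap S_i,W\cap S_{i'})\ge\frac\rho N-50r\ge\frac\rho{2N}\ge1.
\]
By \eqref{e:mix2} and \eqref{e:corr}, with the spins outside $W$ pinned, we get $q(W)\le q_0$ for some $q_0=q_0(N)<1$. By \eqref{e:tensor}, we have $q(U^s)\le q_0$, and then \eqref{e:two} gives
\[
(1-q_0)P_{U^s}\le P_{U\setminus S_i}+P_{U\setminus S_{i'}}.
\]
Averaging over $s$, and using Lemma~\ref{l:chain} and \eqref{e:two}, we find $q(U)\le(1+q_0)/2$.

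\smallskip

\emph{Step 3.} Let $A:=\bigcup_jA_j$. We have $g_i=X_Ag_i$ and $g_{i'}=Y_Ag_{i'}$. By Step~2 and \eqref{e:tensor},
\[
\Big|\Big\la g_i,\sum_jP_{A_j}g_{i'}\Big\ra\Big|=\Big|\Big\la g_i,X_AY_A\sum_jP_{A_j}g_{i'}\Big\ra\Big|\le C(N)\|g_i\|\,\|g_{i'}\|.
\]
We expand the left side of \eqref{e:dir}, use this bound on the terms with $i\ne i'$, and use $P_{A_j}\le1$ on the others.
\end{proof}

The next proposition goes in the opposite direction. If $u$ is increasing and $H_ru$ is small, then resampling a long annulus around a block destroys the gradient of $u$ in that block.

\begin{prop}[Gradients of increasing functions]\label{p:incr}
For every $k\ge5$ and $\eps>0$, there exist $k'>k$ and $C<\infty$ such that the following holds. For every integer $r\ge1$ and every increasing function $u$, with $A_x:=B(rx,k'r)\setminus B(rx,kr)$,
\[
\sum_{x\in\Z^2}\|E_{A_x}P_{b_{r,x}}u\|^2\le\eps\,\cE_r(u)+C\|H_ru\|^2.
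\]
\end{prop}

\begin{proof}
Let $n\ge2k$ be a large integer and $k':=4n$. We write $\theta_x:=P_{b_x}u$.

\smallskip

\emph{Step 1.} We localize the operator $H_r$, as in \cite{Kn,GM}. For $x,y\in\Z^2$, let
\[
\eta(x):=\min\big(1,(2-|x|/n)_+\big),\qquad H^y:=\sum_x\eta(x-y)P_{b_x}.
\]
We claim that
\begin{equation}\label{e:knabe}
\sum_{y\in\Z^2}\|H^yu\|^2\le C\big(\cE_r(u)+n^2\|H_ru\|^2\big).
\end{equation}
With $\omega(x):=\sum_y\eta(y)\eta(y+x)$, the left side equals
\[
\omega(0)\|H_ru\|^2-\sum_{x,x'}\big(\omega(0)-\omega(x-x')\big)\la\theta_x,\theta_{x'}\ra.
\]
We have $\omega(0)\le Cn^2$, and $\omega(0)-\omega(x)=\frac12\sum_y(\eta(y+x)-\eta(y))^2$ is nonnegative. If $|x-x'|_\infty\ge4$, then $P_{b_x}$ and $P_{b_{x'}}$ commute, so $\la\theta_x,\theta_{x'}\ra\ge0$ and the term can be dropped. For the other terms, $\omega(0)-\omega(x-x')\le C$, because $\eta$ is $n^{-1}$-Lipschitz and supported on $O(n^2)$ points. This proves \eqref{e:knabe}.

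\smallskip

\emph{Step 2.} Fix $y$ and let $U:=B(ry,3nr)$. This ball contains every block that appears in $H^y$. Let $\nu$ be the measure obtained by pinning the spins outside $U$. For $|x-y|\le n$, define
\[
B_x:=B(rx,kr)\ \subset\ B'_x:=B(rx,2kr)\ \subset\ U.
\]
We construct an increasing function $T_x$ of $\sigma_{B_x}$ such that
\begin{equation}\label{e:T}
\|E_{U\setminus B_x}\theta_x\|_\nu^2\le C\la\theta_x,T_x\ra_\nu\qquad\text{and}\qquad\Var_\nu T_x\le C\|P_{B'_x}u\|_\nu^2.
\end{equation}
Write $\xi:=\sigma_{B_x}$, $\zeta:=\sigma_{U\setminus B'_x}$ and $u_\zeta(\xi):=\nu(u\mid\xi,\zeta)$. Each $u_\zeta$ is increasing. Set
\[
T_x:=\sum_\zeta\nu(\zeta)\,u_\zeta,\qquad w:=E_{U\setminus B_x}u=\sum_\zeta\nu(\zeta\mid\xi)\,u_\zeta.
\]
Since $b_x$ is separated from $B_x^c$, the weights $\nu(\zeta\mid\xi)$ do not depend on $\sigma_{b_x}$, and $E_{U\setminus B_x}\theta_x=P_{b_x}w$. By \eqref{e:mix}, these weights are at most $e^{C_0}\nu(\zeta)$. Hence both $w$ and $e^{C_0}T_x-w$ are increasing in $\sigma_{b_x}$. The FKG inequality gives
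\[
\|P_{b_x}w\|^2_\nu=\la P_{b_x}w,w\ra_\nu\le e^{C_0}\la P_{b_x}w,T_x\ra_\nu=e^{C_0}\la\theta_x,T_x\ra_\nu,
\]
where the last equality holds because $T_x$ is a function of $\xi$. This is the first bound in \eqref{e:T}. For the second, we use the convexity of the variance and then $\nu(\xi)\le e^{C_0}\nu(\xi\mid\zeta)$:
\[
\Var_\nu T_x\le\sum_\zeta\nu(\zeta)\Var_\nu u_\zeta\le e^{C_0}\sum_\zeta\nu(\zeta)\Var_{\nu(\cdot\mid\zeta)}u_\zeta\le e^{C_0}\|P_{B'_x}u\|_\nu^2.
\]

\smallskip

\emph{Step 3.} Let $T:=\sum_{|x-y|\le n}T_x$. By FKG, $\la\theta_{x'},T_x\ra_\nu\ge0$ for every block $b_{x'}\subset U$. Since $H^yu$ has mean zero under $\nu$,
\[
\sum_{|x-y|\le n}\la\theta_x,T_x\ra_\nu\le\la H^yu,T\ra_\nu\le\|H^yu\|_\nu\,(\Var_\nu T)^{\frac12}.
\]
By \eqref{e:mix} and \eqref{e:corr}, the correlation coefficient of $T_x$ and $T_{x'}$ is at most $C(k)(1+|x-x'|)^{-\alpha}$ in absolute value. Therefore
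\[
\Var_\nu T\le C(k)\,n^{2-\alpha}\sum_{|x-y|\le n}\Var_\nu T_x.
\]
We combine these two displays with \eqref{e:T} and average over the pinned spins. Since $U\setminus B_x\subset A_x$, the Cauchy--Schwarz inequality yields
\[
\sum_{|x-y|\le n}\|E_{A_x}\theta_x\|^2\le C(k)\,n^{1-\frac\alpha2}\,\|H^yu\|\Big(\sum_{|x-y|\le n}\|P_{B'_x}u\|^2\Big)^{\frac12}.
\]
Now sum over $y$. Each $x$ is counted a number of times of order $n^2$, and $\sum_x\|P_{B'_x}u\|^2\le C(k)\cE_r(u)$ by Lemma~\ref{l:bounded}. Using \eqref{e:knabe}, we arrive at
\[
\sum_x\|E_{A_x}\theta_x\|^2\le C(k)\,n^{-\frac\alpha2}\big(\cE_r(u)+n^2\|H_ru\|^2\big).
\]
It remains to choose $n$ so that $C(k)n^{-\alpha/2}\le\eps$.
\end{proof}

Together, the three propositions replace the constant $C_1$ in the second bound of \eqref{e:smooth} by $\frac12$, in a weak sense.

\begin{prop}[Gain at one scale]\label{p:gain}
There exist an integer $K\ge2$ and $C<\infty$ such that the following holds. For every integer $r\ge1$ and every function $F$, there exists $\bar F$ with $\|\bar F-F\|\le C\cE_{Kr}(F)^{1/2}$ such that, for every increasing $u$,
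\begin{equation}\label{e:gain}
|\la H_ru,\bar F\ra|\le\Big(\frac1{2K}\,\cE_r(u)^{\frac12}+C\|H_ru\|\Big)\cE_{Kr}(F)^{\frac12}.
\end{equation}
\end{prop}

\begin{proof}
The parameters are chosen in the following order. Let $\eps:=(4C_1)^{-2}$, and recall that $C_1$ does not depend on $K$. Choose $N$, and then $m$, so that the factor $\frac1N+\frac{C(N)}m$ in \eqref{e:dir} is at most $\eps$. Let $k_1:=100N$. Given $k_j$, let $k'_j$ be provided by Proposition~\ref{p:incr}, and let $k_{j+1}:=k'_j+2$. Finally, take $K\ge\max(1000,5k_m')$ even.

For each $x$, the annuli $A_{x,j}:=B(rx,k'_jr)\setminus B(rx,k_jr)$, $1\le j\le m$, are pairwise separated and contained in $B(rx,Kr/5)$. Define
\[
\bar F:=\frac1N\sum_{i=1}^NF_{e_i},\qquad \bar g_x:=P_{b_x}\bar F,\qquad\theta_x:=P_{b_x}u,\qquad Q:=\frac{C_1}K\cE_{Kr}(F)^{\frac12}.
\]
By \eqref{e:smooth}, the bound on $\|\bar F-F\|$ holds, and $\sum_x\|\bar g_x\|^2\le Q^2$. By \eqref{e:support}, Proposition~\ref{p:dir} applies to the functions $P_{b_x}F_{e_i}$ with $p_0=rx$. Summing its conclusion over $x$ gives
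\[
\frac1m\sum_{j=1}^m\sum_x\|P_{A_{x,j}}\bar g_x\|^2\le\eps Q^2.
\]
We now write
\[
\la H_ru,\bar F\ra=\sum_x\la\theta_x,\bar g_x\ra=\frac1m\sum_{j=1}^m\sum_x\Big(\la\theta_x,P_{A_{x,j}}\bar g_x\ra+\la E_{A_{x,j}}\theta_x,\bar g_x\ra\Big).
\]
The first terms contribute at most $\sqrt\eps\,\cE_r(u)^{1/2}Q$ in absolute value. By Proposition~\ref{p:incr}, the second terms contribute at most $(\sqrt\eps\,\cE_r(u)^{1/2}+C\|H_ru\|)Q$. Since $2\sqrt\eps\,C_1=\frac12$, this is \eqref{e:gain}.
\end{proof}

\begin{thm}[Criterion for subdiffusive relaxation]\label{t:crit}
For every $C_0$ and $\alpha$, there exist $\delta>0$ and $C<\infty$ such that \eqref{e:main} holds for every $(C_0,\alpha)$-mixing monotone planar system, every increasing $F$, every integer $R\ge1$ and every $t\ge0$.
\end{thm}

\begin{proof}
Let $K$ be as in Proposition~\ref{p:gain}, and define $\delta>0$ by $K^{2+\delta}=4K^2$. Fix an increasing function $F$, and set
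\[
\cK_r(s):=\min_G\big(\|F-G\|^2+s\,\cE_r(G)\big).
\]
We claim that for every integer $r\ge1$ and every $s>0$,
\begin{equation}\label{e:step}
\cK_r(4K^2s)^{\frac12}\le\big(1+Cs^{-\frac12}\big)\,\cK_{Kr}(s)^{\frac12}.
\end{equation}
Let $s':=4K^2s$. The minimizer for $\cK_r(s')$ is $u:=(1+s'H_r)^{-1}F$. This resolvent is a convergent series, with nonnegative coefficients, in products of the operators $E_{b_x}$. Hence $u$ is increasing. Let $G$ be the minimizer for $\cK_{Kr}(s)$, and let $\bar G$ be associated with $G$ by Proposition~\ref{p:gain}. Since $F-u=s'H_ru$,
\[
\cK_r(s')=\la F-u,F\ra=\la F-u,F-\bar G\ra+s'\la H_ru,\bar G\ra.
\]
By Proposition~\ref{p:gain}, the right side is at most
\[
\|F-u\|\,\|F-G\|+\big(s'\cE_r(u)\big)^{\frac12}\big(s\,\cE_{Kr}(G)\big)^{\frac12}+C\|F-u\|\,\cE_{Kr}(G)^{\frac12}.
\]
By the Cauchy--Schwarz inequality, the first two terms add up to at most $\cK_r(s')^{1/2}\cK_{Kr}(s)^{1/2}$. The third is at most $Cs^{-1/2}$ times the same product. This proves \eqref{e:step}.

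We iterate \eqref{e:step}. The product $\prod_{j\ge0}(1+C(2K)^{-j})$ converges, so for $r=K^n$ and $s\ge1$,
\begin{equation}\label{e:iter}
\cK_1(r^{2+\delta}s)\le C\,\cK_r(s)\le Cs\,\cE_r(F).
\end{equation}
Next, since $1-e^{-\lambda}\le2\lambda/(1+\lambda)$ for $\lambda\ge0$, the left side of \eqref{e:main} equals
\[
2\la F,(1-e^{-tH})F\ra\le4\Big\la F,\frac{tH}{1+tH}F\Big\ra=4\min_G\big(\|F-G\|^2+t\la G,HG\ra\big).
\]
As $H\le4H_1$, this is at most $4\cK_1(4t)$. Choose $r=K^n$ with $r\le R<Kr$, and use \eqref{e:iter} with $s=1+4tr^{-2-\delta}$. The theorem follows, because $\cE_r\le C\cE_R$ by Lemma~\ref{l:bounded}.
\end{proof}

\begin{rem}
In the last step, the dynamics enters only through the bound $H\le4H_1$. The theorem therefore holds for every $\mu$-reversible single-flip dynamics with bounded rates, such as the Metropolis dynamics, with $C$ depending on the bound on the rates.
\end{rem}

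\begin{rem}
Some assumption like \eqref{e:mix} is needed. The lattice Gaussian free field is monotone and Markov, and it relaxes in a time of order $L^2$. It does not satisfy \eqref{e:mix}.
\end{rem}

\section{Application to the Ising model}\label{s:ising}

\subsection{Known facts}

The Ising model on a finite graph, with couplings $J_{vv'}\ge0$ and field $h\in\R^V$, gives to $\sigma$ a weight proportional to $\exp(\sum J_{vv'}\sigma_v\sigma_{v'}+\sum h_v\sigma_v)$. It is a Markov field and satisfies the FKG lattice condition. On subgraphs of $\Z^2$ and on tori, all couplings are equal to $\beta$. We use the Griffiths inequalities, the Edwards--Sokal coupling (see \cite{Gri}), and the following three results.

\smallskip

(I) \emph{The inequality of Ding, Song and Sun} \cite{DSS}. On any finite graph, for any couplings $J\ge0$ and any field $h$, the covariance of $\sigma_v$ and $\sigma_{v'}$ is at most its value at zero field.

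\smallskip

(II) \emph{Crossing estimates} \cite{DHN}. There exist $c,C>0$ and $\alpha\in(0,1]$ such that, for integers $k\ge0$ and $l\ge2k+1$, the following holds. In the critical FK-Ising model on the annulus $\{k\le|v|_\infty\le l\}$, with any boundary condition, the two boundaries are joined by an open path with probability at most
\[
\min\Big(1-c,\ C\Big(\frac{k+1}l\Big)^\alpha\Big).
\]
This is the box-crossing theorem of \cite{DHN}, applied to dual circuits in successive dyadic annuli.

\smallskip

(III) \emph{The two-point function} (see \cite{DHN}). At $\beta_c$ on $\Z^2$, the correlation $\E[\sigma_0\sigma_v]$ lies between two positive multiples of $(1+|v|)^{-1/4}$.

\subsection{The mixing condition}

If $V\subset\Z^2$, we let $\pi$ be the identity. If $V$ is the box $\Lambda_L$ with periodic boundary condition, we let $\pi(v):=(|v_1|,|v_2|)$. In both cases the Ising model is a monotone planar system.

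\begin{prop}\label{p:mix}
These systems are $(C_0,\alpha)$-mixing, with constants that do not depend on $V$, on $\beta\le\beta_c$, or on the external field.
\end{prop}

\begin{proof}
Let $d$ be the $\ell^\infty$ distance on $\Z^2$ or on the torus. Fix $v\in V$ and integers $k\ge0$, $l\ge2k+1$. We first show that
\begin{equation}\label{e:kl}
A\subset\{d(v,\cdot)\le k\},\quad B\subset\{d(v,\cdot)\ge l\}\quad\Longrightarrow\quad\kappa(A,B)\le C\Big(\frac{k+1}l\Big)^\alpha.
\end{equation}
A pinned measure $\nu$ is an Ising model on a subgraph, with a modified field. We may remove the pinned sites from $A$ and $B$, and assume that both sets remain nonempty. Let $Z(\xi,\zeta):=\nu(\sigma_A=\xi,\sigma_B=\zeta)$, write $\pm$ for the constant configurations, and set
\[
f(\xi,\zeta):=\log\frac{Z(\xi,\zeta)\,Z(-,-)}{Z(\xi,-)\,Z(-,\zeta)},\qquad 4J:=f(+,+).
\]
The FKG lattice condition passes to marginals \cite{KR}. Hence $f$ is increasing in each variable, and $0\le f\le4J$. Since $Z$ is the product of $e^f$, a function of $\xi$ and a function of $\zeta$, the ratio of $Z$ to the product of its marginals lies in $[e^{-8J},e^{8J}]$.

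To bound $J$, contract $A$ and $B$ to two vertices. The joint law of their spins $s,s'$ is proportional to $\exp(Jss'+hs+h's')$ for some $h,h'\in\R$. By changing the field at these two vertices, we can make $h=h'=0$, and the covariance is then $\tanh J$. By (I), $\tanh J$ is at most the correlation of the two contracted vertices at zero field.

By the Griffiths inequalities, this correlation increases if we raise $\beta$ to $\beta_c$, restore the missing sites and edges, and contract the whole of $\{d(v,\cdot)\le k\}$ and the whole of $\{d(v,\cdot)\ge l\}$. On the torus, we have $l\le L/2$ because $B\neq\emptyset$, so the resulting graph is the same as in the plane. By the Edwards--Sokal coupling, the correlation is now a crossing probability as in (II). Thus $J\le C((k+1)/l)^\alpha$, which proves \eqref{e:kl}.

Now let $r\ge\frac12$ and $R\ge2r$, and put $k:=\lfloor r/10\rfloor$ and $l:=\lceil R/3\rceil\ge2k+1$. The set $\pi^{-1}(B(p,r))$ can be covered by a bounded number of $d$-balls of radius $k$ centered at its own points. Each center is at $d$-distance at least $l$ from $\pi^{-1}(B(p,R)^c)$. We obtain \eqref{e:mix} from \eqref{e:kl} and \eqref{e:subadd}.
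\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Combine Proposition~\ref{p:mix} with Theorem~\ref{t:crit}. The same argument gives \eqref{e:main} on the torus, with blocks defined through $\pi$.
\end{proof}

\subsection{Spectral gap and magnetization field}

We apply \eqref{e:main} to linear functions of the spins. Let $F=\sum_{v\in\Lambda_L}c_v\sigma_v$ with $0\le c_v\le1$, and let $R\le L/10$. The preimage of a block $b_{R,x}$ lies in at most four rectangles of side at most $6R$. By (I), the Griffiths inequalities and (III), the variance of $F$ given the spins outside this block is at most $CR^{15/4}$. At most $C(L/R)^2$ blocks contribute, so
\begin{equation}\label{e:linear}
\cE_R(F)\le CL^2R^{\frac74}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Testing with a single spin shows that $\gap\le1$, so we may assume that $L$ is large. Let $M:=\sum_{|v|<L/8}\sigma_v$. By Proposition~\ref{p:mix}, the laws of $\sigma_{B(0,L/8)}$ under any two boundary conditions outside $B(0,L/4)$ have a bounded ratio. The law of $\sigma_{B(0,L/8)}$ under $\mu$ is therefore at least a constant times its law under the critical measure on $\Z^2$. By (III),
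\[
\Var_\mu M=\inf_{m\in\R}\mu\big((M-m)^2\big)\ge cL^{\frac{15}4}.
\]
We take $t=R^{2+\delta}$ in \eqref{e:main} and use \eqref{e:linear}:
\[
2\big(1-e^{-t\gap}\big)\Var_\mu M\le\E\big[(M(\sigma(t))-M(\sigma(0)))^2\big]\le C(R/L)^{\frac74}\Var_\mu M.
\]
For $R=\lfloor c'L\rfloor$ with $c'>0$ small enough, we get $e^{-t\gap}\ge\frac12$, which is the announced bound. The mixing time is always at least a constant times the inverse of the gap.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
For $\beta\le\beta_c$, the Ising measures on $\Lambda_n$ with free boundary condition converge to the unique Gibbs measure on $\Z^2$. The associated semigroups converge uniformly on local functions \cite[Chapter~I]{Lig}. Hence \eqref{e:main} holds on $\Z^2$ for increasing functions of finitely many spins.

\smallskip

(1) Let $f\in C_c^\infty(\R^2)$, and let $f_\pm$ be its positive and negative parts. The functions $\int\Phi_af_\pm$ are increasing and linear in the spins, with coefficients at most $a^{15/8}\|f\|_\infty$. Let $R:=\lceil(1+t_a)^{1/(2+\delta)}\rceil$, so that $aR\to0$. By \eqref{e:main} and \eqref{e:linear}, for small $a$,
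\[
\E\Big[\Big(\int\big(\Phi_a(t_a)-\Phi_a(0)\big)f\Big)^2\Big]\le C(f)\,(aR)^{\frac74}\longrightarrow0.
\]
By \cite[Theorem~1.2]{FM}, the family $(\Phi_a)_{a\in(0,1]}$ is tight in $\mathcal C^\gamma_{\mathrm{loc}}(\R^2)$ for every $\gamma<-\frac18$. By stationarity, so is the family of differences $\Phi_a(t_a)-\Phi_a(0)$. The last display shows that its only limit point as $a\to0$ is $0$.

\smallskip

(2) Let $M_L:=\sum_{v\in\Lambda_L}\sigma_v$, $R:=\lceil t^{1/(2+\delta)}\rceil$ and $L:=nR$. By \eqref{e:main}, \eqref{e:linear} and (III), if $n$ is a large enough constant, then
\[
\E[M_L(\sigma(0))\,M_L(\sigma(t))]\ge cL^{\frac{15}4}-CL^2R^{\frac74}\ge\frac c2L^{\frac{15}4}.
\]
By the Cauchy--Schwarz inequality and translation invariance,
\[
\E[\sigma_v(0)\sigma_{v'}(t)]=\la e^{-tH/2}\sigma_v,e^{-tH/2}\sigma_{v'}\ra\le\E[\sigma_0(0)\sigma_0(t)].
\]
Therefore $\E[\sigma_0(0)\sigma_0(t)]\ge\frac c2L^{-1/4}$, as desired.

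\smallskip

(3) For $\beta<\beta_c$, the ratio $L^{-2}\Var M_L$ tends to $\chi(\beta)<\infty$. Arguing as for Theorem~\ref{t:gap} and letting $L\to\infty$, we find that for every integer $R\ge1$,
\[
1-\exp\big(-R^{2+\delta}\gap\big)\le CR^{\frac74}/\chi(\beta).
\]
We conclude by taking $R=\lfloor c\chi(\beta)^{4/7}\rfloor$ with $c$ small. If this integer is $0$, then $\chi(\beta)$ is bounded and the bound $\gap\le1$ suffices.
\end{proof}

\appendix
\section{}\label{s:app}

This appendix contains the proofs that were postponed in Section~\ref{s:crit}.

\begin{proof}[Proof of Lemma~\ref{l:bounded}]
List as $c_1,\dots,c_m$ the cells $rx+[0,r)^2$ that meet $U$, and let $b_1,\dots,b_m$ be the corresponding blocks. We have $m\le C(n)$ and $\dist(c_i,b_i^c)\ge r$. Put $c_{<i}:=c_1\cup\dots\cup c_{i-1}$ and $U_i:=(U\cap b_i)\setminus c_{<i}$, and resample $U_1,\dots,U_m$ in turn.

By \eqref{e:mix2}, the law used for $\sigma_{U\cap c_i}$ at step $i$ is at least $c>0$ times its conditional law given the spins in $U^c\cup c_{<i}$. These spins are not modified afterwards. Consequently,
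\[
T:=E_{U_1}\cdots E_{U_m}=c^mE_U+(1-c^m)T',
\]
where $T'$ is a Markov kernel preserving $\mu$, and hence a contraction of $L^2(\mu)$. For $G=P_UF$, we get
\[
c^m\|G\|\le\|G-TG\|\le\sum_i\|P_{U_i}G\|=\sum_i\|P_{U_i}F\|\le\sum_i\|P_{b_i}F\|.
\]
The lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:chain}]
We use path coupling \cite{BD}. Pin the spins outside $U$. In both cases, $\bigcup_{j<i}U_j$ and $\bigcup_{j>i}U_j$ are separated, and $\kappa(U_{i-1},U_{i+1})\le C$ by \eqref{e:mix2}. Thus $(\sigma_{U_i})_i$ is a Markov chain. In either direction, and after any further pinning, two copies of this chain can be coupled to meet within two steps with probability at least some $c>0$.

Define the distance between two configurations as the number of pieces on which they differ. Consider two configurations that differ only on $U_i$. Choose $s$ uniformly in $\{1,\dots,\ell\}$, and resample $U^s$ in both. If $s\not\equiv i$, the results can be made equal. If $s\equiv i$, only the two segments adjacent to $U_i$ are affected. In each of them, we couple the two chains two steps at a time, moving away from $U_i$, and keep them equal once they meet. This creates at most $2/c$ differing pieces per segment on average.

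The expected distance after resampling is therefore at most $(1+4/c)/\ell$, which is at most $\frac12$ for $\ell$ large. So the self-adjoint operator $Q:=\ell^{-1}\sum_sE_{U^s}$ divides Lipschitz constants by at least two, and its nonconstant eigenfunctions have eigenvalue at most $\frac12$. This holds for every configuration outside $U$, and means that $1-Q\ge\frac12P_U$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:dl}]
We follow \cite{AAV}. Let $\psi_0:=\psi$, $\psi_j:=E_j\psi_{j-1}$ and $P_i:=1-E_i$, so that $P_i\psi_i=0$. If $E_j$ commutes with $E_i$, then $\|P_i\psi_j\|\le\|P_i\psi_{j-1}\|$. In any case, $\|P_i\psi_j\|\le\|P_i\psi_{j-1}\|+\|\psi_j-\psi_{j-1}\|$. Hence
\[
\|P_i\phi\|^2\le D\sum_{j:\,E_iE_j\ne E_jE_i}\|\psi_j-\psi_{j-1}\|^2.
\]
We sum over $i$, and use $\|\psi_j-\psi_{j-1}\|^2=\|\psi_{j-1}\|^2-\|\psi_j\|^2$.
\end{proof}

\end{document}
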